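\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\dd}{\partial}
\newcommand{\ctor}{(\C^\times)^2}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\Rot}{\operatorname{Rot}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\conj}{\operatorname{conj}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\BG}{\operatorname{BG}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{exa}[lem]{Example}

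\begin{document}
\title[Refined counts of real curves in every genus]{Block--G\"ottsche invariants of every genus as refined counts of real curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mikhalkin showed that real rational curves through points on the boundary of a toric surface, counted with signs and sorted by quantum index, reproduce a Block--G\"ottsche invariant. We extend this to every genus and to points in the open torus. Incidence with such a point is imposed on a tropical curve canonically attached to the real curve. With ordinary incidence the corresponding identity holds for sufficiently dilated generic configurations. In the plane it fails on an open set of configurations, for every degree $d\ge2$ and every genus, whatever weights are used.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Quantum index and refined curve counting}
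Block and G\"ottsche \cite{BG} assigned to plane tropical curves multiplicities which are Laurent polynomials in a variable $q$. Their sum over the irreducible curves of degree $d$ and genus $g$ through $3d-1+g$ generic points of $\R^2$ is a polynomial $\BG_{d,g}(q)$ independent of the points \cite{IM}. At $q=1$ it gives the number of complex curves \cite{Mi05}.

Mikhalkin \cite{Mi17} found a meaning for $q$ in real algebraic geometry. If a real curve divides its complexification and meets the coordinate axes only in real points, then the signed area bounded by its logarithmic image is $\pi^2k$ for a half-integer $k$, the \emph{quantum index}. He counted, with weights $\pm q^k$, the oriented real rational curves whose coordinatewise squares pass through $3d$ positive points on the axes. The result does not depend on the points, and it is $(q^{1/2}-q^{-1/2})^{3d-2}$ times the refined tropical count with the same boundary conditions. These are Theorems 5 and 7 of the arXiv version of \cite{Mi17}.

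Here the genus is zero and all the points lie on the toric boundary, so the polynomials $\BG_{d,g}$ themselves are not reached. Still in genus zero and with boundary conditions, Blomme allowed pairs of conjugate points \cite{Bl1} and toric varieties of higher dimension \cite{Bl2}. Itenberg and Shustin \cite{IS1,IS2,IS3} constructed refined invariants in genus one for certain toric surfaces, and in genus two for the plane. They fix all the boundary points and put $g$ more points in different non-positive quadrants. The tropical multiplicities which compute their elliptic invariants are not products over vertices \cite{IS1}. In all genera $\BG_{d,g}$ has an interpretation in complex Gromov--Witten theory, due to Bousseau \cite{Bou}. To our knowledge it has not been obtained from an invariant count of real curves.

\subsection{Results in the plane}
We remove both restrictions. In this subsection we treat the plane with no boundary conditions. The general statements, which contain Mikhalkin's identity, are in Section \ref{sec-enum}.

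We consider real curves of degree $2d$ and genus $g$ with a chosen half $S$ of the normalization. The boundary of $S$ must lie in the closed positive quadrant and touch each axis $d$ times. We call these \emph{positive curves}. For $g=0$ they are the squares considered in \cite{Mi17}. The index $k(S)$ and the sign $\sigma(S)$ are defined as there, by logarithmic area and logarithmic rotation.

Let $F$ be the equation of the curve. The spine of Passare and Rullg\aa rd \cite{PR} is a tropical curve built from the mean values of $\log|F|$ on tori disjoint from the curve. Replacing means by minima gives another tropical curve, which we call the \emph{lower spine}. It stays within a bounded distance of the amoeba. Let $R_{d,g}$ be the sum of $\sigma(S)q^{k(S)}$ over the positive curves whose lower spine contains $3d-1+g$ generic points of $\R^2$, each curve taken with the integer intersection multiplicity \eqref{mult}.

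\begin{thm}[case of the plane]
The polynomial $R_{d,g}$ does not depend on the points.
\end{thm}

\begin{thm}[case of the plane]
$R_{d,g}=(q^{1/2}-q^{-1/2})^{3d-2+2g}\,\BG_{d,g}$.
\end{thm}

One would prefer to ask that the real curve itself pass through the points. The next two theorems show how far this is possible.

\begin{thm}[case of the plane]
Let $x_1,\dots,x_{3d-1+g}\in\R^2$ be tropically generic and let $t$ be large. The sum of $\sigma(S)q^{k(S)}$ over the positive curves with marked real points over $tx_1,\dots,tx_{3d-1+g}$ is $2^{3d-1+g}R_{d,g}$.
\end{thm}

\begin{thm}[short version]
Let $d\ge2$ and $0\le g\le\binom{d-1}2$. There is a non-empty open set of configurations through which no positive curve of index $d^2/2$ passes, although $q^{d^2/2}$ occurs in $R_{d,g}$.
\end{thm}

So no choice of weights makes Theorem 3 true for all generic configurations. Some change in the incidence condition is unavoidable.

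\subsection{Method}
Periods give integral affine coordinates on the space of positive curves, and the holes of the amoeba single out some of these periods. For Harnack curves such coordinates are due to Kenyon and Okounkov \cite{KO}. We show that the space of positive curves, weighted by $\sigma q^k$, is a cycle with coefficients built from the holes. These coefficients are modelled on tropical homology \cite{IKMZ}.

Most degenerations, among them the shrinking of an oval, are invisible to the holes and contribute nothing. Only the creation of a real crossing remains. In \cite{Mi17} such contributions cancel because two closed curves in a quadrant have intersection number zero. Here they cancel because the winding number of the real curve vanishes outside the amoeba. The tropical computation then extends the vertex-by-vertex count of \cite{Mi17} to graphs with cycles. We do not treat non-real boundary points.

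\setcounter{thm}{0}

\section{Conventions and notations}

\subsection{Positive curves}
Let $\Delta\subset\R^2$ be a convex lattice polygon with non-empty interior. Let $\C\Delta\supset\ctor$ be its toric surface and $\dd\C\Delta$ the union of the toric divisors. We write $(z,w)$ for the coordinates of $\ctor$ and put $\Log(z,w)=(\log|z|,\log|w|)$. Fix $g\ge0$ and set
$$m=\#(\dd\Delta\cap\Z^2),\qquad n=m-1+g.$$

\begin{defn}\label{def-pos}
A \emph{positive curve} consists of a smooth connected real projective curve $C$ of genus $g$ with $C\smallsetminus\R C$ disconnected, the closure $S$ of one of the two halves, and a real map $h:C\to\C\Delta$ such that
\begin{enumerate}
\item the cycle $h_*C$ is defined by a polynomial $F$ with Newton polygon $2\Delta$, and $h^*\dd\C\Delta=2P$, where $P=p_1+\dots+p_m$ is a sum of distinct real points;
\item $z$ and $w$ are positive on $\R C\smallsetminus P$;
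\item $h$ is birational onto its image.
\end{enumerate}
\end{defn}

We denote such a curve by $S$, and put
$$u=\Log\circ h,\qquad \Phi=\Big(\frac{dz}z,\frac{dw}w\Big)\in H^0(K_C(P))^2.$$
The residue of $\Phi$ at $p_i$ is $-2\vec n_i$, where $\vec n_i$ is the primitive outer normal to a side of $\Delta$. The point $h(p_i)$ is determined by its \emph{momentum} $\mu_i=\lim_{p\to p_i}\det(u(p),\vec n_i)$. Let $Z$ be the divisor of common zeros of the two components of $\Phi$. It is disjoint from $P$. We call $S$ \emph{immersed} if $Z=0$.

\subsection{Index and sign}\label{sec-index}
Put
$$k(S)=\frac1{4\pi^2}\int_S d\log|z|\wedge d\log|w|=\frac1{4\pi^2}\int_S d\arg z\wedge d\arg w .$$
The integrals agree because $\frac{dz}z\wedge\frac{dw}w$ vanishes on $C$. This is a quarter of the quantum index of $h(C)$. Thus the square of a curve of quantum index $k$ has $k(S)=k$.

We recall from \cite{Mi17} why $k$ is discrete. Replace each $p_i$ by a half-circle. The argument map $\Arg$ becomes a continuous map from a compact surface to $(\R/2\pi\Z)^2$. It sends the real arcs to $0$ and the half-circles to closed geodesics. Hence $k$ depends only on its homotopy class relative to the boundary. It defines a cycle in the quotient of the torus by $\pm1$, so $k\in\frac12\Z$.

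For immersed $S$ the logarithmic Gauss map $[\Phi]:C\to\C\mathbb P^1$ has degree $m-2+2g$. Let $\Rot(S)$ be the degree of its restriction $\dd S\to\R\mathbb P^1$, with $\R\mathbb P^1$ oriented counterclockwise. The two degrees have the same parity, and we put
$$\sigma(S)=(-1)^{(m-2+2g+\Rot(S))/2}.$$
For $g=0$ this is the sign of \cite{Mi17}, up to a factor depending only on $m$.

\subsection{Constraints and tropical curves}\label{sec-trop}
Choose any set $J$ of sides of $\Delta$. For a side in $J$ of lattice length $l$ we prescribe $l$ distinct momenta, listed in increasing order. If $J$ contains all the sides we impose the Menelaus condition $\sum\mu_i=0$. These choices $\PP$ form a convex set $U$, open in its linear span. Put
$$s=\dim U,\qquad r=n-s,$$
and number the momenta so that $\mu_1,\dots,\mu_s$ are coordinates on $U$. A \emph{configuration} is a point $(\PP,x)=(\PP,x_1,\dots,x_r)$ of $U\times(\R^2)^r$.

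A tropical curve of degree $\Delta$ is a balanced piecewise linear map from a connected graph $\Gamma$ to $\R^2$, with $m$ leaves of weight one in the directions $\vec n_i$. Its genus is $b_1(\Gamma)$. An oriented edge $e$ with weighted direction $\vec n_e\in\Z^2$ has momentum $\det(y,\vec n_e)$, where $y$ is any point of its image. The curve passes through $(\PP,x)$ if it contains the points $x_j$ and its leaves have the prescribed momenta.

We use the following standard facts, see \cite[Sections 2 and 4]{Mi05} and \cite{GM}. They hold for configurations outside a finite union of linear hyperplanes, which we call \emph{tropically generic}.
\begin{itemize}
\item[(T1)] No curve of degree $\Delta$ and genus less than $g$ passes through the configuration.
\item[(T2)] Finitely many curves of degree $\Delta$ and genus $g$, with all valences at least three, pass through it. They are trivalent with non-parallel edges at each vertex. They are embedded except for transversal crossings of edges. No $x_j$ is a vertex or a crossing.
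\item[(T3)] For these curves each component of $\Gamma\smallsetminus\{x_1,\dots,x_r\}$ is a tree containing exactly one of the ends numbered $s+1,\dots,m$.
\end{itemize}
Such a curve has $m-2+2g$ vertices. Put $m_v=|\det(\vec n_e,\vec n_{e'})|$ for two edges at the vertex $v$, and
$$\BG^J_{\Delta,g}=\sum_\Gamma\prod_v\frac{q^{m_v/2}-q^{-m_v/2}}{q^{1/2}-q^{-1/2}}.$$
For $J=\emptyset$ this is the invariant of \cite{BG,IM}.

\section{Periods and lower spines}

\subsection{Periods}
Let
$$\Lambda=H_1(S\smallsetminus P,\ \dd S\smallsetminus P;\ \Z).$$
This lattice has rank $n$, and the intersection pairing makes it dual to $H_1(S,P;\Z)$. The form
$$\eta=\log|z|\,d\arg w-\log|w|\,d\arg z$$
satisfies $d\eta=\Im(\frac{dz}z\wedge\frac{dw}w)$. On $S$ it equals $\det(u,\Im\Phi)$, it is closed, and it vanishes along $\dd S$. So each $\delta\in\Lambda$ has a \emph{period}
$$\Pi(\delta)=\frac1\pi\int_\delta\eta .$$
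Let $\delta_i$ be a small half-circle around $p_i$, oriented so that $\int_{\delta_i}\Im\Phi=2\pi\vec n_i$. Then $\Pi(\delta_i)=2\mu_i$.

\begin{prop}\label{prop-per}
Immersed positive curves form a smooth manifold of dimension $n$. The periods of a basis of $\Lambda$ are local coordinates on it.
\end{prop}

We identify the cotangent space at $S$ with $\Lambda\otimes\R$ by $\delta\mapsto d\Pi(\delta)$.

\subsection{The lower spine}
Let $F\ne0$ be any Laurent polynomial with exponents in $2\Delta$. Its amoeba is $\Log\{F=0\}$. For $\nu\in\Z^2$ let $E_\nu$ be the set of $x\in\R^2$ such that $F/(z^{\nu_1}w^{\nu_2})$ is a null-homotopic map $\Log^{-1}(x)\to\C^\times$. The non-empty sets $E_\nu$ are convex and are the components of the complement of the amoeba \cite{FPT}. We call them \emph{holes}, and we call $\nu$ the order of $E_\nu$. All orders lie in the Newton polygon of $F$, and each vertex of this polygon is an order.

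The Ronkin function $N_F(x)$ is the mean of $\log|F|$ over $\Log^{-1}(x)$. It is convex, and on $E_\nu$ it equals $c_\nu+\langle\nu,x\rangle$ for a constant $c_\nu$. The spine of \cite{PR} is the corner locus of the maximum of these affine functions.

\begin{defn}
Put
$$b_\nu(F)=\sup_{x\in E_\nu}\ \min_{\Log^{-1}(x)}\Big|\frac F{z^{\nu_1}w^{\nu_2}}\Big|,$$
with $b_\nu=0$ if $E_\nu=\emptyset$. The \emph{lower spine} $T(F)$ is the set of $x\in\R^2$ at which $\max_\nu(\log b_\nu+\langle\nu,x\rangle)$ is attained more than once.
\end{defn}

Clearly $b_\nu\le e^{c_\nu}$. For a vertex $\nu$ of the Newton polygon both sides equal the modulus of the corresponding coefficient. Unlike $e^{c_\nu}$, the number $b_\nu$ tends to zero when the hole closes.

\begin{prop}\label{prop-cont}
The functions $b_\nu$ are semialgebraic and continuous in $F$. All points of $T(F)$ lie within a distance from the amoeba bounded in terms of $\Delta$.
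\end{prop}

A different continuous version of the spine was introduced for Harnack curves by Olarte \cite{Ol}.

Now let $F$ be the equation of a positive curve, and let $\lambda$ be a generic path from $E_\nu$ to $E_{\nu'}$. Orient $u^{-1}(\lambda)\cap S$ as the boundary of the preimage of the left side of $\lambda$, and let $\delta(\nu,\nu')\in\Lambda$ be its class. Its pairing with $\beta\in H_1(S,P)$ is the intersection number of $\lambda$ with $u(\beta)$, which is a locally finite cycle in the amoeba. So the class does not depend on $\lambda$. It extends linearly to a class $\delta(a)$ for every integer combination $a$ of holes of total degree zero, with $\delta([\nu']-[\nu])=\delta(\nu,\nu')$.

\begin{prop}\label{prop-jensen}
For $\delta=\delta(\nu,\nu')$ we have
$$\nu'-\nu=\frac1\pi\int_\delta(-d\arg w,\ d\arg z),\qquad c_{\nu'}-c_\nu=\Pi(\delta).$$
\end{prop}

The first formula is the description of orders by linking numbers in \cite{Mi00}. The second is a form of Deninger's formula for the Mahler measure \cite{De}, see also \cite{KO}.

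\section{Refined enumeration in every genus}\label{sec-enum}

\subsection{Invariance}
A positive curve is a \emph{solution} for $(\PP,x)$ if it has the momenta $\PP$ on the sides in $J$ and $x_1,\dots,x_r\in T(F)$.

We check in Section \ref{sec-cycle} that a generic configuration has the following properties. There are finitely many solutions, and all are immersed. For each of them $x_j$ lies inside an edge of $T(F)$, which separates the regions of two orders $\nu_j$ and $\nu_j'$. The functions
$$\phi_j=\log b_{\nu'_j}-\log b_{\nu_j}+\langle\nu'_j-\nu_j,x_j\rangle$$
are smooth near the solution, and together with $\mu_1,\dots,\mu_s$ they are local coordinates. Put $\delta^j=\delta(\nu_j,\nu'_j)$ and
\begin{equation}\label{mult}
\begin{split}
\mult(S)={}&\det(\delta_1,\dots,\delta_s,\delta^1,\dots,\delta^r)\\
&\cdot\sign\det(\delta_1,\dots,\delta_s,d\phi_1,\dots,d\phi_r).
\end{split}
\end{equation}
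Both determinants are taken in the same basis of $\Lambda$. The result depends neither on this basis nor on the ordering of the pairs $\nu_j,\nu'_j$. Define
$$R^J_{\Delta,g}(\PP,x)=\sum_S\sigma(S)\mult(S)\,q^{k(S)},$$
where $S$ runs over the solutions.

\begin{thm}\label{thm-inv}
For all $\Delta$, $g$ and $J$ the polynomial $R^J_{\Delta,g}=R^J_{\Delta,g}(\PP,x)$ does not depend on the generic configuration.
\end{thm}

\subsection{Comparison with the tropical count}

\begin{thm}\label{thm-bg}
For all $\Delta$, $g$ and $J$ we have
$$R^J_{\Delta,g}=(q^{1/2}-q^{-1/2})^{m-2+2g}\,\BG^J_{\Delta,g}.$$
\end{thm}

If $g=0$ and $J$ contains all the sides, then $r=0$ and all multiplicities equal $1$. In this case $z$ and $w$ have real square roots on $C$, and Theorem \ref{thm-bg} is Mikhalkin's identity. The proof does not use the invariance of the tropical count, so it also reproves the theorem of \cite{IM} for curves with leaves of weight one. Together with \cite{Mi05} it gives the following.

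\begin{coro}
The number of irreducible complex curves of genus $g$ with Newton polygon $\Delta$ through $m-1+g$ generic points of $\ctor$ is determined by the real count $R^\emptyset_{\Delta,g}$.
\end{coro}

\begin{exa}
Let $\Delta$ be the unit square, $g=0$ and $J=\emptyset$. Positive curves are squares of curves $a+bz+cw+dzw=0$. Their only holes come from the four vertices, and three points of the lower spine determine $|a|:|b|:|c|:|d|$. There is one curve with $abcd<0$, and its two halves contribute $q+q^{-1}$. There is one with $abcd>0$, and each of its halves contributes $-1$. The total is $(q^{1/2}-q^{-1/2})^2$.
\end{exa}

\subsection{Ordinary incidence}
Consider positive curves with momenta $\PP$, together with points $o_1,\dots,o_r\in\dd S$ such that $u(o_j)=x_j$. If there are finitely many of these and all are immersed, let $\tilde R(\PP,x)$ be the sum of $\sigma(S)q^{k(S)}$ over them.

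\begin{thm}\label{thm-ord}
If $(\PP,x)$ is tropically generic, then for all large $t$
$$\tilde R(t\PP,tx)=2^r\,(q^{1/2}-q^{-1/2})^{m-2+2g}\,\BG^J_{\Delta,g}.$$
\end{thm}

Let $\Delta_d$ be the triangle with vertices $(0,0)$, $(d,0)$, $(0,d)$, and put $g_d=\binom{d-1}2$. By \cite[Section 2]{IM} the leading term of $\BG_{d,g}$ is $\binom{g_d}gq^{g_d-g}$ for $0\le g\le g_d$. So $q^{d^2/2}$ has coefficient $\binom{g_d}g\ne0$ in $R^\emptyset_{\Delta_d,g}$.

\begin{thm}\label{thm-no}
Let $\Delta=\Delta_d$ with $d\ge2$. There is a non-empty open set of configurations of $2d+1$ points in $\R^2$ which do not lie on $u(\dd S)$ for any positive curve $S$, of any genus, with $k(S)=d^2/2$.
\end{thm}

Since $2d+1\le3d-1+g$, this gives the statement in the introduction.

\section{Proofs}

\subsection{Proof of Propositions \ref{prop-per}, \ref{prop-cont} and \ref{prop-jensen}}

\begin{proof}[Proof of Proposition \ref{prop-per}]
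The logarithmic tangent bundle of $\C\Delta$ is trivial. So the deformations of $(C,P,h)$ which keep the contact orders are governed by the normal sheaf
$$\NN=\operatorname{coker}\big(\Phi:T_C(-P)\to\mathcal O_C^2\big).$$
If $H^1(\NN)=0$ they form a manifold with tangent space $H^0(\NN)$, cf.\ \cite[Section 3.B]{HM}. The map $\xi\mapsto\omega=\det(\xi,\Phi)$ identifies $\NN$ modulo torsion with $K_C(P-Z)$. As $m\ge3$, the real deformations form an $n$-dimensional manifold whenever $\deg Z\le1$.

Trivialize a real one-parameter family smoothly and equivariantly, and let $\xi$ be the variation of $(\log z,\log w)$. The variation of $\eta$ is
$$\det(\Re\xi,\Im\Phi)+\det(u,d\Im\xi)=\Im\det(\xi,\Phi)+d\det(u,\Im\xi).$$
Since $\Im\xi=0$ on $\dd S$, the variation of $\Pi(\delta)$ is $\frac1\pi\int_\delta\Im\omega$.

Suppose that all these integrals vanish for a real form $\omega\in H^0(K_C(P))$. Then $\omega$ has no poles, and $\Im\omega$ is the differential of a harmonic function on $S$ which vanishes on $\dd S$. So $\omega=0$. By dimension, the real forms are identified with $\operatorname{Hom}(\Lambda,\R)$. For $Z=0$ this proves the proposition.
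\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-cont}]
The pairs $(F,e^x)$ with $x\in E_\nu$ form a union of connected components of a semialgebraic set. So $b_\nu$ is semialgebraic. It is lower semicontinuous because the condition $x\in E_\nu$ is open in $F$.

To prove upper semicontinuity we divide by a monomial and take $\nu=0$. Then $b_0$ is invariant under the action of $\ctor$. Let $F_t\to F$ with $b_0(F_t)>b>0$. Choose translates $G_t$ of $F_t$ which are null-homotopic and of modulus at least $b$ on the unit torus. The Ronkin function attains its minimum on $E_0$, so $N_{G_t}(0)\le N_{F_t}(0)$. By Mahler's inequality the coefficients of $G_t$ are bounded, and we may assume $G_t\to G$. The limit is again null-homotopic and of modulus at least $b$ on the unit torus.

All invariant polynomials take the same values at $F$ and $G$. So the closures of their orbits contain a common closed orbit. By the Hilbert--Mumford criterion this orbit contains a limit $H(y)=\lim_{\zeta\to0}G(\zeta^{\vec n}y)$ with $\vec n\in\Z^2$. For $y$ in the unit torus, $G(\zeta^{\vec n}y)$ is a polynomial in $\zeta$. On $|\zeta|=1$ it has winding number zero and modulus at least $b$. So it has no zeros in the unit disk, and its modulus there is at least $b$. Hence $b_0(H)\ge b$. Invariance and lower semicontinuity give $b_0(F)\ge b_0(H)\ge b$.

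Suppose the last assertion fails. After translation we obtain $F_t\to F\ne0$ with $0\in T(F_t)$ and with the amoebas receding to infinity. Then $F$ has no zeros in $\ctor$, so it is a monomial and has only one hole. By continuity of the $b_\nu$ this contradicts $0\in T(F_t)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-jensen}]
Take for $\lambda$ a generic segment of rational slope. The statement is invariant under $SL_2(\Z)$, so we may assume that $\lambda$ goes upwards from $(X,Y_0)$ to $(X,Y_1)$. The cycle $M=u^{-1}(\lambda)\subset C$ is oriented by $d\arg z$. The integrals of $d\arg z$, $d\arg w$ and $\eta$ over $M$ are twice their integrals over $\delta$. The argument principle gives
$$\nu'_2-\nu_2=\frac1{2\pi}\int_Md\arg z,\qquad \nu'_1-\nu_1=-\frac1{2\pi}\int_Md\arg w.$$
Jensen's formula in $w$, averaged over $|z|=e^X$, gives
$$N_F(X,Y_1)-N_F(X,Y_0)=\nu_2(Y_1-Y_0)+\frac1{2\pi}\int_M(Y_1-\log|w|)\,d\arg z.$$
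Subtracting the linear parts we get $c_{\nu'}-c_\nu=\frac1{2\pi}\int_M\eta$.
\end{proof}

\subsection{Two lemmas}
The first lemma is the classical dimension estimate for Severi varieties.

\begin{lem}\label{lem-dim}
Consider a semialgebraic family of distinct real reduced curves in $\ctor$. Let $Y$ be the normalization of the closure in $\C\Delta$ of a generic member, and let $Q\subset Y$ be the reduced preimage of $\dd\C\Delta$. Assume that $Q$ avoids the torus-fixed points. Then the tangent space to the family embeds in the space of real forms in $H^0(K_Y(Q-Z))$.

Suppose that two points of $Y$ give tangent branches in $\ctor$, or have the same image in $\dd\C\Delta$. Then the values of these forms at the two points satisfy a fixed non-trivial linear relation.
\end{lem}

\begin{proof}
Near a generic member the family has a simultaneous normalization, the contact orders are constant, and tangencies and coincidences persist. A tangent vector gives a form $\omega=\det(\xi,\Phi)$ as above. Up to sign it is the residue of $\frac{\dot F}F\frac{dz}z\wedge\frac{dw}w$, where $F$ is the reduced equation. So it vanishes only if $\dot F$ is proportional to $F$.

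At two tangent branches we may take for $\xi$ the velocity of their common point, and the two values of $\Phi$ are proportional. At two points of $Q$ with the same image, both residues of $\omega$ are fixed non-zero multiples of the velocity of that image.
\end{proof}

Note that $K_Y(Q)$ is very ample on each component containing at least three points of $Q$. Any other component contains two such points. It is the closure of a translated subtorus, and $K_Y(Q)$ is trivial on it.

\begin{lem}\label{lem-cover}
Let $h$ satisfy conditions (1) and (2) of Definition \ref{def-pos}, with distinct momenta on each side in $J$. If $\delta_1,\dots,\delta_s$ and the classes $\delta(a)$ span $\Lambda\otimes\Q$, then $h$ is birational onto its image.
\end{lem}

\begin{proof}
Let $Y$ be the normalization of the image, of genus $g'\le g$. The set $Q$ consists of $m'$ real points, with $3\le m'\le m$. The Riemann--Hurwitz formula gives
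\begin{equation}\label{RH}
2g-2+m\ge\deg(C/Y)\,(2g'-2+m').
\end{equation}
If the degree exceeds one, then $g'+m'-1<n$. But $g'+m'-1$ is the rank of $H_1(Y/\conj,Q)$. So some non-zero $\beta\in H_1(S,P)$ maps to zero in this group. Such a class pairs trivially with every $\delta(a)$. It also pairs trivially with $\delta_i$ for $i\le s$, since no other point of $P$ has the same image as $p_i$. This contradicts the hypothesis.
\end{proof}

\subsection{The cycle of positive curves}\label{sec-cycle}
Let $\mathbb P$ be the projective space of real polynomials with exponents in $2\Delta$. Let $V\subset\mathbb P\times U$ be the set of pairs $(F,\PP)$ given by positive curves, and let $\bar V$ be its closure. These sets are semialgebraic in the coordinates $e^{\mu_i}$. By Lemma \ref{lem-dim} we have $\dim V\le n$, and the non-immersed curves form a subset of dimension less than $n$.

Triangulate $\bar V$ semialgebraically, as the complement of a subcomplex in a finite complex. We require that the open $n$-simplices consist of immersed positive curves. We also require that two things be constant on each open simplex. These are the set of orders of the holes, and the collection of sets of orders which realize the maximum in the definition of $T(F)$ at some point.

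Over a simplex $\tau$, the set of $(F,\PP,x)$ with all $x_j\in T(F)$ has dimension at most $\dim\tau+r$. The space of configurations has dimension $n+r$. So for a generic configuration the points of $\bar V$ which satisfy the constraints are finite in number and lie in open $n$-simplices. For the same reason no $x_j$ is a vertex of $T(F)$, and the $b_\nu$ are smooth at these points. Sard's theorem gives the remaining transversality claimed in Section \ref{sec-enum}.

A \emph{sheet} is an open $n$-simplex with a continuous choice of the half $S$. On a sheet $\sigma$, $k$, $\Lambda$ and the classes $\delta(\nu,\nu')$ are constant. For a tuple $a=(a_1,\dots,a_r)$ of degree zero combinations of holes put
$$D(a)=\det(\delta_1,\dots,\delta_s,\delta(a_1),\dots,\delta(a_r)).$$
This requires a basis of $\Lambda$, and by Proposition \ref{prop-per} the same basis orients the sheet $\tau$. So the chain
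\begin{equation}\label{chain}
\sigma\,q^k\,D(a)\,[\tau]
\end{equation}
does not depend on the basis.

\begin{prop}\label{prop-cycle}
Let $\tau'\subset\bar V$ be an $(n-1)$-simplex, and let $a_1,\dots,a_r$ be degree zero combinations of holes which are present on $\tau'$. Then $\tau'$ has coefficient zero in the boundary of the sum of the chains \eqref{chain} over all sheets adjacent to $\tau'$.
\end{prop}

Fix $\tau'$, $a$ and a generic point $f_0=(F_0,\PP_0)$ of $\tau'$. Call an adjacent sheet \emph{essential} if $D(a)\ne0$ on it. By a \emph{strip} we mean a map $\zeta\mapsto y\zeta^{2\vec n}$ from $\C\mathbb P^1$, where $y\in\R_{>0}^2$ and $\vec n$ is primitive.

\begin{lem}\label{lem-limit}
Let $S_t$ be a sequence in an essential sheet which tends to $f_0$. Then a subsequence converges to a real stable map $h_0:(C_0,P)\to\C\Delta$ of one of two kinds.
\begin{itemize}
\item[(A)] It is a positive curve with $\deg Z\le1$.
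\item[(B)] The curve $C_0$ has no contracted components and exactly one node. The node has real branches and is mapped to $\ctor$. Each component of the normalization $\hat C$ is either mapped birationally or is a strip, and $\Phi$ has no zeros on $\hat C$. Different components have different images. The points $h_0(p_i)$ are distinct, and the branches of the reduced image in $\ctor$ are pairwise transversal.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: the Newton polygon of $F_0$ is $2\Delta$.} Scale the equations so that $F_t\to F_0$. If $\nu$ is the order of a hole of $F_0$, then $c_\nu(F_t)$ converges. By Proposition \ref{prop-jensen} the periods of $\delta(a_1),\dots,\delta(a_r)$ converge. So do the periods of $\delta_1,\dots,\delta_s$. As $D(a)\neq0$, all periods converge. In particular $c_{\nu'}-c_\nu$ converges for every vertex $\nu'$ of $2\Delta$. Hence the coefficient of $F_0$ at $\nu'$ is non-zero.

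Pass to a stable limit $h_0$. By Step 1 its image meets $\dd\C\Delta$ in finitely many points, none of them torus-fixed.

\emph{Step 2: no homology can collapse.} Let $\Xi$ be a connected component of a fibre of $h_0$. Let $A_t\subset C_t$ be the subsurface which converges to a small regular neighbourhood of $\Xi$. Suppose that $\beta\in H_1(S_t,P)$ is carried by the image of $A_t$ in $S_t=C_t/\conj$, and that $\dd\beta$ does not involve $p_1,\dots,p_s$. We claim that $\beta=0$. Indeed, the paths which define the $\delta(a_j)$ can be chosen away from $u(A_t)$. So $\beta$ is orthogonal to all the columns of $D(a)$.

In particular $A_t$ contains no component of $\R C_t$. Otherwise that component would be null-homologous in $S_t$, so it would be all of $\dd S_t$. But $\dd S_t$ visits every toric divisor.

\emph{Step 3: behaviour at the boundary.} Suppose that $h_0(\Xi)\in\dd\C\Delta$. By the argument principle, the non-contracted branches through $\Xi$ meet $\dd\C\Delta$ with total multiplicity $2\,\#(\Xi\cap P)$. So $\Xi$ contains a point of $P$, and it is real. If it contained two, they would lie over a side not in $J$, and a path joining them in $A_t$ would contradict Step 2. So the total multiplicity is two.

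A real branch of multiplicity one would leave the closed positive quadrant. This is impossible, because smooth real points of $C_0$ are limits of real points. If there were two conjugate branches, the component of $\R C_t$ through the point of $P$ would lie in $A_t$. Hence there is exactly one branch through $\Xi$, and it is real.

\emph{Step 4: dimension count.} Let the non-contracted components of $C_0$ have geometric genera $g_1,\dots,g_c$. By Step 3 they are real and they share the $m$ boundary contacts among themselves. Let $Y$ be the normalization of the reduced curve $\{F_0=0\}$. Near $f_0$ the polynomial determines $\PP$, so Lemma \ref{lem-dim} applied to $\tau'$ gives
\begin{equation}\label{count}
m+g-2=n-1\le h^0(K_Y(Q))\le\sum g_l+m-c.
\end{equation}
Therefore $(c,\sum g_l)$ is $(1,g)$, $(2,g)$ or $(1,g-1)$.

By Step 3, a contracted tree of rational curves which is attached to the non-contracted part at one point carries at most one marked point. If it is attached at two points it carries none. Both are excluded by stability.

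In the case $(1,g)$ the curve $C_0$ is therefore smooth. The map is birational by Lemma \ref{lem-cover}. Since $K_{C_0}(P)$ is very ample, Lemma \ref{lem-dim} gives $\deg Z\le1$. This is kind (A).

In the case $(2,g)$ the curve $C_0$ consists of two smooth real components with one common point.

In the case $(1,g-1)$ either $C_0$ is irreducible with one node, or it has one contracted subcurve of arithmetic genus one attached at one point. In the second situation $A_t$ is a conjugation-invariant torus with one hole. Conjugation reverses its orientation, so it fixes a non-zero class in $H_1(A_t;\Q)\subset H_1(C_t;\Q)$. This class survives in $H_1(S_t;\Q)$, contrary to Step 2. So there is a node. If its branches were conjugate, $A_t$ would be an invariant annulus without real points on its boundary. Since $\R C_t$ separates conjugate points, $A_t$ would contain a component of $\R C_t$. So the branches are real.

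In the last two cases the node is mapped to $\ctor$ by Step 3, and both inequalities in \eqref{count} are equalities. The second equality and \eqref{RH} show that the images of the components are distinct, and that each component is birational or a strip. The first shows that every real form in $H^0(K_Y(Q))$ is tangent to $\tau'$. The remaining assertions of (B) follow from Lemma \ref{lem-dim} and the remark after it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-cycle}]
Near $f_0$ the space $\bar V$ is a union of half-balls glued along $\tau'$. By invariance of domain, a germ of an $n$-manifold mapped injectively to $(\bar V,f_0)$ covers exactly two of these half-balls. A germ of a half-space at a boundary point covers exactly one. We group the essential sheets according to their limits, each limit being taken with its half. Distinct limits have disjoint neighbourhoods, so no sheet is counted twice.

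\emph{Limits of kind (A).} The real deformations of $h_0$ form an $n$-manifold $B$ which maps injectively to $\bar V$. On $B$ both $k$ and $D(a)$ are constant. It suffices to show that the period orientation multiplied by $\sigma$ extends to an orientation of $B$, since then the two sheets cancel. This is clear if $Z=0$.

Otherwise $Z$ is one real point. After a real linear change of the components of $\Phi$, the first component has a simple zero there. This zero persists as a real point $o$ on nearby curves. In a real local coordinate $\zeta$ centred at $o$ we have
$$\Phi=\big(\zeta\cdot(\text{unit}),\ \alpha+O(\zeta)\big)\,d\zeta,$$
where $\alpha$ is a function on $B$. The curve is immersed exactly when $\alpha\ne0$.

Evaluation of the first component of $\xi$ at $o$ is well defined on $\NN$. The map $\xi\mapsto\det(\xi,\Phi)$ sends its kernel isomorphically onto $K_C(P-o)$. On the one-dimensional quotients it induces multiplication by $\alpha$. Since $H^1(K_C(P-o))=0$, the Jacobian of the period map on $B$ is $\alpha$ times a continuous function without zeros.

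On the other hand, as $\zeta$ runs through a small real interval, the vector $\Phi/d\zeta$ crosses the second axis once, at height $\alpha$. So the values of $\Rot$ for $\alpha>0$ and for $\alpha<0$ differ by two. Thus $\sigma$ is a constant multiple of $\sign\alpha$, as required.

\emph{Limits of kind (B).} The halves $S_t$ converge to a half $\hat S$ of $\hat C$. We sum over all limits with the same $\hat S$. A \emph{crossing} is an unordered pair of distinct points $p,p'\in\dd\hat S\smallsetminus P$ with $u(p)=u(p')$. If $\hat S$ is disconnected we require that they lie on different components. Let $\epsilon(p,p')=-\epsilon(p',p)$ be the sign of the determinant of the two oriented tangent vectors to $u(\dd\hat S)$.

For any crossing, identifying $p$ with $p'$ gives a nodal curve $C_0$ whose map has no automorphisms. Its normal sheaf is the dualizing sheaf twisted by $P$, which has no $H^1$. So its real deformations form an $n$-manifold. The deformations which keep the node are those of $\hat S$, and they form a smooth hypersurface $\{\theta=0\}$. In suitable real local coordinates near the node the deformed curve is
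$$X_1X_2=-\theta,$$
where $\Im X_1\ge0$ on $\hat S$ near $p$ and $\Im X_2\ge0$ on $\hat S$ near $p'$.

The half $\hat S$ deforms to a half $S$ exactly for $\theta>0$, and $S$ is obtained from $\hat S$ by attaching a band. If $D(a)\ne0$ for these curves, they are positive by Lemma \ref{lem-cover}, and they form one essential sheet. If $D(a)=0$, including this crossing does not change the sum.

We have $k(S)=k(\hat S)$ by Section \ref{sec-index}. We also have $\Rot(S)=\Rot(\hat S)$, because the two real arcs of the hyperbola turn through opposite angles. Hence $\sigma q^k$ is the same for all crossings.

Choose a basis $\beta_1,\dots,\beta_{n-1}$ of $H_1(\hat S,P)$. It orients $\tau'$ by means of the periods of $\hat S$. Let $\beta_{pp'}$ be a $1$-chain in $\hat S$ with boundary $p-p'$ modulo $P$. Closed up along the band, it completes the $\beta_l$ to a basis of $H_1(S,P)$. Up to a universal sign, the last element of the dual basis of $\Lambda$ is the arc $\delta_0$ given by $X_1=\sqrt\theta\,e^{i\psi}$, $0\le\psi\le\pi$.

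Write $\frac{dz}z\wedge\frac{dw}w=\rho\,dX_1\wedge dX_2$ at the origin of the coordinates. The sign of $\rho$ is $\epsilon(p,p')$. Near this point $\eta$ differs from the imaginary part of a real holomorphic primitive of $\frac{dz}z\wedge\frac{dw}w$ by the differential of a function which is constant on the real plane. Therefore
$$\Pi(\delta_0)=\frac\rho\pi\Im\int_{\delta_0}X_1\,dX_2+o(\theta)=\rho\,\theta+o(\theta).$$
All periods are smooth up to $\theta=0$, since $\Lambda$ is generated by arcs which avoid the node. So the sheet induces on $\tau'$ the chosen orientation multiplied by $\epsilon(p,p')$, up to a universal sign.

In our basis $D(a)$ is the determinant of the pairings of the classes $\delta_i$, $\delta(a_j)$ with $\beta_1,\dots,\beta_{n-1},\beta_{pp'}$. Up to the common factor $\pm\sigma q^k$, the total contribution of $\hat S$ is thus the same determinant with $\beta_{pp'}$ replaced by $\sum\epsilon(p,p')\beta_{pp'}$. Adding elements of $H_1(\hat S,P;\Q)$ to this chain does not change the determinant. So we may replace it by any rational chain $\Theta$ in $\hat S$ with
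\begin{equation}\label{theta}
\dd\Theta=\sum_{\text{crossings}}\epsilon(p,p')(p-p')\pmod P.
\end{equation}

Suppose that $\hat S$ is connected. Let $\ind(y)$ be the degree of the proper map $u:\hat S\smallsetminus P\to\R^2$ at a point $y\notin u(\dd\hat S)$. It vanishes in the holes, and it drops by one when $y$ crosses $u(\dd\hat S)$ from left to right. Let $\Theta$ be $\dd\hat S$, with each arc between crossing points taken with the mean of the values of $\ind$ on its two sides. This coefficient drops by $\epsilon(p,p')$ at $p$ for each crossing $\{p,p'\}$, so \eqref{theta} holds. The intersection number of $u(\Theta)$ with a generic path is, up to sign, the increment of $\frac12\ind^2$ along the path. It vanishes if the path joins two holes.

If $\hat S=\hat S_1\sqcup\hat S_2$, take $\Theta=\ind_2\cdot\,\dd\hat S_1+\ind_1\cdot\,\dd\hat S_2$. Again \eqref{theta} holds, and now the intersection number is the increment of $\ind_1\ind_2$ up to sign.

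In both cases $\Theta$ pairs trivially with $\delta(\nu,\nu')$ for all holes of $F_0$. Since the points $h_0(p_i)$ are distinct, each $\delta_i$ is also such a class, for the two holes along the tentacle of $p_i$. So the determinant vanishes.
\end{proof}

\subsection{Proof of invariance}

\begin{proof}[Proof of Theorem \ref{thm-inv}]
Let $\Z_\nu$ be the constant sheaf on the open set $\{b_\nu>0\}\subset\bar V$, extended by zero. Every amoeba has a hole, so there is an exact sequence
$$0\to\FF\to\bigoplus_\nu\Z_\nu\to\Z\to0.$$
The stalk of $\FF$ consists of the degree zero combinations of holes. Let $\kappa\in H^1(\bar V;\FF)$ be the coboundary of $1$. The projection $\bar V\to U$ is proper. Let $\iota\in H^s_c(\bar V;\Z)$ be the pull-back of the generator of $H^s_c(U;\Z)$. We obtain a class
$$\iota\cup\kappa^r\in H^n_c(\bar V;{\textstyle\bigwedge^r}\FF).$$

The sheaf $\bigwedge^r\FF$ is constant on open simplices, so this group is the cokernel of the last simplicial coboundary map. Proposition \ref{prop-cycle} says that the chains \eqref{chain} define a homomorphism from it to $\Z[q^{\pm1/2}]$. The value of this homomorphism on $\iota\cup\kappa^r$ involves no configuration. We now compute it using a generic one.

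For $y\in\R^2$ let $W_y\subset\bar V$ be the set where $y\in T(F)$. It is closed by Proposition \ref{prop-cont}. Outside $W_y$ the unique order which realizes the maximum at $y$ is locally constant, and it lifts $1$ to a section of $\bigoplus\Z_\nu$. This lifts $\kappa$ to a class $\kappa_y$ with support in $W_y$. Likewise $\iota$ lifts to a class $\iota_\PP$ with support over $\PP$.

The product $\iota_\PP\cup\kappa_{x_1}\cup\dots\cup\kappa_{x_r}$ is supported at the solutions. Near a solution $W_{x_j}=\{\phi_j=0\}$, and $\kappa_{x_j}$ is the Thom class of this hypersurface multiplied by $[\nu'_j]-[\nu_j]$. So each solution contributes $\sigma(S)\mult(S)q^{k(S)}$, up to a sign depending only on $r$ and $s$.
\end{proof}

\subsection{The tropical limit: proof of Theorems \ref{thm-bg} and \ref{thm-ord}}
Fix a tropically generic $(\PP,x)$. Consider configurations
$$(\PP^t,x^t)=t(\PP,x)+O(1),\qquad t\to\infty.$$
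For Theorem \ref{thm-bg} we choose them generic in the sense of Section \ref{sec-enum}. In both theorems the curves to be counted have momenta $\PP^t$, and their amoebas pass within a bounded distance of each $x_j^t$. In the case of Theorem \ref{thm-bg} this follows from Proposition \ref{prop-cont}.

\emph{Step 1: degeneration.} Take a sequence of such curves with $t\to\infty$. Pass to a subsequence in which $(C_t,P)$ converges to a real stable marked curve $C_0$, with dual graph $G$. For each vertex $v$ choose a base point in the corresponding part of $C_t$, and let $y_v$ be the value of $u$ there. We make these choices so that conjugate vertices have the same $y_v$.

Away from $P$ the functions $z$ and $w$ omit $0$ and $\infty$, and they take every value a bounded number of times. By Montel's theorem, after division by their values at a base point, a subsequence converges on compact subsets of the corresponding component minus its special points. In particular we may assume that their winding numbers around the necks are constant.

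On a neck, $\log|z|$ is its winding number times $\log|\zeta|$ plus a harmonic function. This function has the same mean and bounded oscillation on the two boundary circles, so it is constant up to $O(1)$. The same holds for $w$, and near $P$. Hence the winding numbers give balanced integer slopes on $G$. The $y_v$ and the lengths of the necks satisfy, up to $O(1)$, the linear equations of a tropical curve with these slopes. The lengths tend to infinity, so a bounded correction gives a true conjugation-invariant tropical curve at bounded Hausdorff distance from the amoeba.

An edge fixed pointwise by conjugation has even slope, because its vanishing cycle meets $\R C_t$ in two points where $z,w>0$. Halve the slopes of these edges and of the leaves. Then $G/\conj$ becomes a tropical curve of degree $\Delta$ through a configuration $t(\PP,x)+O(1)$. By (T1),
$$g\le b_1(G/\conj)\le b_1(G)\le g.$$
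So all components of $C_0$ are rational, all valences in $G$ are at least three, and conjugation acts trivially on $H_1(G)$. It also fixes the leaves, so it is the identity on $G$. By (T2) we obtain a curve of the same type as one of the tropical curves $\Gamma$ through $(\PP,x)$. It lies at bounded distance from $t\Gamma$.

\emph{Step 2: the curves near $t\Gamma$.} The curve $C_0$ has a real projective line with three real special points for each vertex $v$ of $\Gamma$. A half of $C_t$ determines a half of each line, hence a cyclic order on the outgoing edges at $v$. Put $\epsilon_v=\sign\det(\vec n_e,\vec n_{e'})$ for consecutive edges $e,e'$.

Conversely, choose the signs $\epsilon_v$ arbitrarily. At the nodes take real local coordinates with positive imaginary part on the chosen halves. The real curves near $C_0$ with a compatible half are exactly those obtained by the gluings $\zeta\zeta'=-\exp(-\ell_e/2)$ with all $\ell_e$ large. The half $S$ is a thickening of $\Gamma$.

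There is a unique pair $\Phi$ of forms with simple poles at $P$ whose periods around the necks and the points of $P$ are those of $-2\vec n_e\,d\zeta/\zeta$. It is real. As a section of the relative dualizing sheaf twisted by $P$, it depends holomorphically on the gluing parameters, including at $C_0$. The lattice $\Lambda$ is generated by the arcs across the edges and leaves, and on these $\Im\Phi$ has periods in $2\pi\Z^2$. Therefore $\exp\int\Phi$ defines a map satisfying (1) and (2) of Definition \ref{def-pos} exactly when $\Re\Phi$ is exact on $S\smallsetminus P$. So these maps correspond to the solutions $(y,\ell)$ of
\begin{equation}\label{close}
y_{v'}-y_v-\ell_e\vec n_e=A_e(\ell)\qquad\text{for all bounded edges }e=vv'.
\end{equation}
The functions $A_e$ are analytic in the gluing parameters. So they are bounded, and their derivatives tend to zero as all lengths grow.

On each component of $C_0$ the pair $\Phi$ has no zeros and the Gauss map has degree one. It sends the special points to the directions $[\vec n_e]$, so its real degree is $-\epsilon_v$. Hence our curves are immersed and $\Rot(S)=-\sum\epsilon_v$. Cut $S$ along the arcs across the edges and straighten their images under $\Arg$. The piece at $v$ then covers a triangle of signed area $4\pi^2\epsilon_vm_v/2$. Thus
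\begin{equation}\label{weights}
\sigma(S)=\prod_v\epsilon_v,\qquad k(S)=\sum_v\epsilon_vm_v/2.
\end{equation}

\emph{Step 3: the lower spine conditions.} Let $e_j$ be the edge containing $x_j$. By (T3), an integer flow on $\Gamma$ can be prescribed arbitrarily on the first $s$ leaves and on $e_1,\dots,e_r$, and it is then determined. So the arcs across these leaves and edges form a basis of $\Lambda$.

Let $L(y,\ell)\in\R^n$ have the components
$$\det(y_v,\vec n_i)-\mu_i^t\quad(i\le s),\qquad \det(y_v-x_j^t,\vec n_{e_j})\quad(j\le r),$$
where $v$ is a vertex of the leaf or edge in question. Together with the left-hand sides of \eqref{close} they form an affine map between spaces of equal dimension. This map is invertible. Indeed, for a vector in the kernel of its linear part the momenta form a flow which vanishes on the chosen leaves and edges. So all momenta vanish, and then all $y_v$ and $\ell_e$ vanish.

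Fix a large constant $M$ and let $B$ be the set of solutions of \eqref{close} with $|L|\le M$. For large $t$, the contraction principle shows that $L$ maps $B$ diffeomorphically onto a ball. By Step 1 we can choose $M$ so that, for large $t$, every curve to be counted lies in one of these sets $B$. The sets belonging to different $\Gamma$ or to different signs are disjoint.

Translate $x_j^t$ to the origin. Every limit of equations of curves in $B$ then vanishes in $\ctor$ exactly on a translated subtorus of direction $\vec n_{e_j}$. Its amoeba is a line, with two holes whose orders $\nu_j,\nu'_j$ are the vertices of its Newton segment. The class $\delta^j=\delta(\nu_j,\nu'_j)$ is the arc across $e_j$. We order the two holes so that $\int_{\delta^j}\Im\Phi=2\pi\vec n_{e_j}$. Thus $\delta_1,\dots,\delta_s,\delta^1,\dots,\delta^r$ is a basis of $\Lambda$, and by Lemma \ref{lem-cover} the set $B$ consists of positive curves.

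By Proposition \ref{prop-cont} all other $b_\nu$ tend to zero, while $\log b_\nu-c_\nu\to0$ for $\nu=\nu_j,\nu_j'$. So on $B$ the condition $x_j^t\in T(F)$ reads $\phi_j=0$. By Proposition \ref{prop-jensen},
\begin{align*}
\phi_j&=\Pi(\delta^j)+\langle\nu'_j-\nu_j,x^t_j\rangle+o(1)\\
&=\frac1\pi\int_{\delta^j}\det(u-x_j^t,\Im\Phi)+o(1)
=2\det(y_v-x_j^t,\vec n_{e_j})+O(1).
\end{align*}
Similarly $\Pi(\delta_i)=2\det(y_v,\vec n_i)+O(1)$. For large $t$ the bounds on these errors do not depend on $M$.

Hence for large $M$ the map $(\Pi(\delta_i)-2\mu_i^t,\ \phi_j):B\to\R^n$ has degree $\pm1$ over the origin. It has the same degree as the period map of our basis, translated by a constant. The latter is a local diffeomorphism of the connected manifold $B$, so the degree is $+1$ for the period orientation. By \eqref{mult} the multiplicities of the solutions in $B$ add up to $1$.

Summing over the signs and using \eqref{weights}, we find that $\Gamma$ contributes
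$$\sum_{\epsilon}\prod_v\epsilon_v\,q^{\epsilon_vm_v/2}=\prod_v\big(q^{m_v/2}-q^{-m_v/2}\big).$$
Together with Theorem \ref{thm-inv} this proves Theorem \ref{thm-bg}.

\emph{Step 4: ordinary incidence.} A real point over $x_j^t$ lies deep inside the neck or leaf $e_j$, on one of its two sides $\zeta=\pm\exp(-l_j/2)$. For each choice of sides we add to \eqref{close} the unknowns $l_j$ and the equations
$$y_v+l_j\vec n_{e_j}-x_j^t=A'_j,\qquad \det(y_v,\vec n_i)-\mu_i^t=A''_i.$$
The right-hand sides are analytic in $\zeta$, $\zeta'$ and the gluing parameters. So again they are bounded and their derivatives tend to zero. The linear part is invertible by Step 3. Hence for large $t$ there is exactly one solution for each of the $2^r$ choices of sides and each choice of the $\epsilon_v$. By \eqref{weights} this proves Theorem \ref{thm-ord}. \qed

\subsection{Harnack curves: proof of Theorem \ref{thm-no}}
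A curve of maximal quantum index is a simple Harnack curve, possibly with solitary nodes, and $u$ maps $S\smallsetminus P$ homeomorphically onto its amoeba; see \cite[Section 3]{Mi17} and \cite{Mi00,MR}. In particular $u(\dd S)$ lies on the boundary of the amoeba. Also the Jacobian of $u$ does not change sign on $S$, so the Gauss map sends each half into a closed half-plane.

Choose $y_1,\dots,y_{2d+1}\in\R^2$ so that no line through two of them has rational direction, and so that $y_1$ lies inside the triangle $y_2y_3y_4$. We claim that for small $\varepsilon$ a neighbourhood of $\varepsilon y$ has the required property. If not, there are $\varepsilon_t\to0$, $y^t\to y$ and positive curves $S_t$ of index $d^2/2$ with $\varepsilon_ty^t_j\in u(\dd S_t)$ for all $j$. We pass to subsequences freely, and we find two disjoint paths in $S_t$ whose images cross.

\emph{The first path.} Holes are convex, so the first four points do not lie on the boundary of a single hole. Hence some segment $\lambda_t$ within distance $O(\varepsilon_t)$ of the origin joins two different holes. By Proposition \ref{prop-jensen} the cycle $u^{-1}(\lambda_t)\subset C_t$ has a component which is not null-homologous in $\ctor$. These components converge to a continuum with more than one point. It lies in the unit torus and in the limit $Y$ of the curves $h(C_t)$.

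Choose a non-real point $p$ of this continuum. We avoid the singular points of the reduced curve $Y$ and the finitely many points over limits of branch points of a coordinate projection. Then near $p$ the curves $h(C_t)$ are unions of graphs converging to $Y$, and each graph lies in one half. So near $p$ the Gauss map of $Y$ takes values in a closed half-plane. Its value at $p$ is real, because $p$ is not isolated in the intersection of $Y$ with the unit torus. By the open mapping theorem the Gauss map is constant near $p$. So this component of $Y$ is a translated subtorus.

Take points $p_t\to p$ over $\lambda_t$. In the graph through $p_t$ take a path through $p_t$ converging smoothly to the real direction of the subtorus. Its image under $\varepsilon_t^{-1}\Log$ converges on compact sets to a straight line $\{l=0\}$ of rational direction. Here $l$ is a real affine function.

\emph{The second path.} In the coordinates $\varepsilon_t^{-1}(z-1,w-1)$ the curves $h(C_t)$ converge to an algebraic curve in $\C^2$ of degree at most $2d$, which contains $y_1,\dots,y_{2d+1}$. In these coordinates $\varepsilon_t^{-1}\Log$ converges to the real part. The function $l$ takes distinct values at the $y_j$, so it is non-constant on some component of the limit. That component contains a compact path with $\Re l<0$ at one end and $\Re l>0$ at the other. Approximate it by paths in $h(C_t)$.

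For large $t$ the logarithmic images of the two paths intersect. One path is close to the non-real point $p$ and the other is close to $(1,1)$, so they project to disjoint subsets of $S_t=C_t/\conj$. This contradicts the injectivity of $u$. \qed

\begin{thebibliography}{99}

\bibitem{BG} F.~Block and L.~G\"ottsche, \emph{Refined curve counting with tropical geometry}, Compos. Math. 152 (2016), 115--151.

\bibitem{Bl1} T.~Blomme, \emph{A tropical computation of refined toric invariants}, Geom. Topol. 29 (2025), 3129--3185.

\bibitem{Bl2} T.~Blomme, \emph{Refined count of oriented real rational curves}, arXiv:2107.07286.

\bibitem{Bou} P.~Bousseau, \emph{Tropical refined curve counting from higher genera and lambda classes}, Invent. Math. 215 (2019), 1--79.

\bibitem{De} C.~Deninger, \emph{Deligne periods of mixed motives, $K$-theory and the entropy of certain $\Z^n$-actions}, J. Amer. Math. Soc. 10 (1997), 259--281.

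\bibitem{FPT} M.~Forsberg, M.~Passare and A.~Tsikh, \emph{Laurent determinants and arrangements of hyperplane amoebas}, Adv. Math. 151 (2000), 45--70.

\bibitem{GM} A.~Gathmann and H.~Markwig, \emph{The Caporaso--Harris formula and plane relative Gromov--Witten invariants in tropical geometry}, Math. Ann. 338 (2007), 845--868.

\bibitem{HM} J.~Harris and I.~Morrison, \emph{Moduli of curves}, Springer, 1998.

\bibitem{IKMZ} I.~Itenberg, L.~Katzarkov, G.~Mikhalkin and I.~Zharkov, \emph{Tropical homology}, Math. Ann. 374 (2019), 963--1006.

\bibitem{IM} I.~Itenberg and G.~Mikhalkin, \emph{On Block--G\"ottsche multiplicities for planar tropical curves}, Int. Math. Res. Not. (2013), no.~23, 5289--5320.

\bibitem{IS1} I.~Itenberg and E.~Shustin, \emph{Real enumerative invariants relative to the anti-canonical divisor and their refinement}, arXiv:2303.06203.

\bibitem{IS2} I.~Itenberg and E.~Shustin, \emph{Real enumerative invariants relative to the toric boundary and their refinement}, arXiv:2401.06718.

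\bibitem{IS3} I.~Itenberg and E.~Shustin, \emph{Quantum index, Arnold--Rokhlin surfaces, and real enumerative geometry}, arXiv:2607.21251.

\bibitem{KO} R.~Kenyon and A.~Okounkov, \emph{Planar dimers and Harnack curves}, Duke Math. J. 131 (2006), 499--524.

\bibitem{Mi00} G.~Mikhalkin, \emph{Real algebraic curves, the moment map and amoebas}, Ann. of Math. 151 (2000), 309--326.

\bibitem{Mi05} G.~Mikhalkin, \emph{Enumerative tropical algebraic geometry in $\R^2$}, J. Amer. Math. Soc. 18 (2005), 313--377.

\bibitem{Mi17} G.~Mikhalkin, \emph{Quantum indices and refined enumeration of real plane curves}, Acta Math. 219 (2017), 135--180; arXiv:1505.04338.

\bibitem{MR} G.~Mikhalkin and H.~Rullg\aa rd, \emph{Amoebas of maximal area}, Int. Math. Res. Not. (2001), no.~9, 441--451.

\bibitem{Ol} J.~A.~Olarte, \emph{The moduli space of Harnack curves in toric surfaces}, arXiv:1706.02399.

\bibitem{PR} M.~Passare and H.~Rullg\aa rd, \emph{Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope}, Duke Math. J. 121 (2004), 481--507.

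\end{thebibliography}
\end{document}
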